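# Minimal flows without distal points are Li–Yorke chaotic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every minimal compact metric system without a distal point contains a strongly scrambled Cantor set. This solves a problem of Akin, Glasner, Huang, Shao and Ye. More generally, for an extension of minimal flows of any countable group, either the generic point is distal in its fibre, or the generic fibre is strongly Li–Yorke chaotic and the generic point belongs to an uncountable scrambled set. It follows that minimal semi-distal systems are point-distal, and that minimal Li–Yorke sensitive systems are Li–Yorke chaotic. We also construct an open proximal extension of minimal homeomorphisms that has a countably infinite fibre and raises entropy from zero to infinity. Together these results answer the four questions posed by Cao and Shao.

## 1. Introduction

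Throughout, $G$ is a countably infinite group and a *flow* is an action of $G$ by homeomorphisms of a compact metric space. The notation $g\to\infty$ means that $g$ leaves every finite set, except when $G=\mathbb Z$, where it means $g\to+\infty$. A point $x$ is *recurrent* if $g_nx\to x$ for some $g_n\to\infty$. A property is *generic* if it holds on a residual set.

A set is *scrambled* if any two distinct points $x,x'$ in it satisfy
$$\liminf_{g\to\infty}d(gx,gx')=0,\qquad \limsup_{g\to\infty}d(gx,gx')>0 .$$
It is *strongly scrambled* if each such pair is also recurrent in $X\times X$. A flow is *(strongly) Li–Yorke chaotic* if it contains an uncountable (strongly) scrambled set.

Let $\pi:X\to Y$ be an extension of minimal flows. A point $x$ is *$\pi$-distal* if $\inf_{g\in G}d(gx,gx')>0$ for every other point $x'$ of its fibre. When $Y$ is trivial, such a point is called *distal*, and a minimal flow that has one is *point-distal*. By the theorem of Veech and Ellis [V1, E], a point-distal flow has a residual set of distal points. Up to an almost one-to-one extension, it is built from isometric and almost one-to-one extensions.

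Akin, Glasner, Huang, Shao and Ye asked whether all other minimal systems are chaotic.

> **Problem** ([AGHSY, Problem 5.23], as restated in [CS, Question 2]). Is every minimal system that is not point-distal Li–Yorke chaotic?

### Previously known results

A minimal flow is *strictly PI* if it is built from proximal and isometric extensions and inverse limits. It is *PI* if it has a strictly PI proximal extension. The following cases of the problem were known.

* Minimal systems that are not PI are strongly Li–Yorke chaotic [AGHSY] and Li–Yorke sensitive [SY]. Dai [D] treats non-PI extensions.
* A proximal extension that is not almost one-to-one has uncountable strongly scrambled sets in its generic fibres. A strictly PI system that is not point-distal is Li–Yorke chaotic [AGHSY].
* An almost proximal extension is either almost finite-to-one or has uncountable strongly scrambled sets in its generic fibres [CS].
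* Huang and Yi [HY] proved a dichotomy of this kind for almost periodically forced circle flows.

The remaining case is that of general PI flows. Such a flow is only a factor of a tower. The factor map is proximal, so it could collapse the scrambled sets that the tower provides.

### New results

Call a pair *$\delta$-separated* if $\limsup_{g\to\infty}d(gx,gx')\ge\delta$. Call a set $K$ *$\delta$-chaotic* if
$$\liminf_{g\to\infty}\operatorname{diam}(gK)=0$$
and every pair of distinct points of $K$ is $\delta$-separated. If these pairs are also recurrent, call $K$ *strongly $\delta$-chaotic*. Such sets are scrambled and strongly scrambled, respectively.

**Theorem A.** *Let $\pi:X\to Y$ be an extension of minimal flows. Exactly one of the following holds.*

**(I)** *The generic point of $X$ is $\pi$-distal.*

**(II)** *There is $\delta>0$ with both of the following properties.*

* **(a)** *For generic $y\in Y$, the fibre $\pi^{-1}(y)$ contains a strongly $\delta$-chaotic Cantor set.*
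* **(b)** *For generic $x\in X$, every neighbourhood of $x$ contains a Cantor set $K\subset\pi^{-1}(\pi x)$ such that $K\cup\{x\}$ is $\delta$-chaotic.*

An almost proximal extension with a $\pi$-distal point is almost finite-to-one [CS], so Theorem A contains the dichotomy of Cao and Shao.

**Corollary B.** *A minimal continuous map of a compact metric space that has no distal point has a strongly $\delta$-chaotic Cantor set, for some $\delta>0$. In particular:*

1. *Every minimal Li–Yorke sensitive system is strongly Li–Yorke chaotic.*
2. *Every minimal semi-distal system (one without strongly scrambled pairs) is point-distal.*
3. *In a system that is not Li–Yorke chaotic, every minimal subsystem is point-distal.*

Here all notions refer to forward time. A system is *Li–Yorke sensitive* if, for some $\delta>0$, every point $x$ is a limit of points that are proximal to $x$ and $\delta$-separated from it. Akin and Kolyada [AK] asked whether this implies Li–Yorke chaos. Hantáková found a non-transitive counterexample and left the minimal case open [H, Question 2]. Statement 1 settles that case.

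The last theorem shows that "generic" cannot be replaced by "every" in Theorem A. It also answers Questions 1, 3 and 4 of [CS] negatively.

**Theorem C.** *There is an open proximal extension $\pi:X\to Y$ of minimal homeomorphisms such that:*

1. *$Y$ is a finite-to-one extension of an odometer, $h_{\rm top}(Y)=0$ and $h_{\rm top}(X)=\infty$;*
2. *the fibres over one orbit are countably infinite, and all other fibres are Cantor sets;*
3. *$X$ has no distal point but is not Li–Yorke sensitive.*

Recurrence of pairs in Theorem A cannot be upgraded to recurrence of triples in general. The free group $F_2$ acts minimally and proximally on its boundary, but properly on triples of distinct boundary points. We do not decide whether this upgrade is possible for $G=\mathbb Z$.

### Method

The proximal steps of the canonical PI tower are families of closed subsets of $X$. We show that, in a suitable such family, the orbit of *every* point of $X$ moves away from the orbit of almost every set infinitely often (Section 3). This separation takes place in $X$ itself, so no factor map can destroy it. It already solves the Problem (Section 4).

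Recurrence requires a second idea. We lift a random exchangeable sequence through the tower, and prove by transfinite induction that its pairs are recurrent with respect to Borel functions (Section 5).

## 2. Preliminaries

Fix decreasing sets $G_n\subset G$ such that $g\to\infty$ means that $g$ eventually lies in each $G_n$. Let $\omega(x)$ be the set of limit points of $gx$ as $g\to\infty$. We write $2^X$ for the space of nonempty closed subsets of $X$ and $M(X)$ for the space of Borel probability measures.

We use the following standard facts; see [Au, G2, dV].

**(F1) Semigroups.** The semigroup $\beta G$ acts on every flow. The ultrafilters along which $g\to\infty$ form a closed left ideal $G^*$, and $\omega(x)=G^*x$. We call a set or tuple *proximal* if some $p\in G^*$ maps it to a single point. By compactness, this holds exactly when every finite subset $F$ has $\liminf_{g\to\infty}\operatorname{diam}(gF)=0$.

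Let $I$ be any minimal left ideal of $\beta G$.

* We have $pv=p$ for all $p\in I$ and all idempotents $v\in I$.
* If $Z$ is minimal and $z\in Z$, then $Iz=Z$, and $vz=z$ for some idempotent $v\in I$.
* Every element of $I$ maps each fibre of a proximal extension to a single point.

If $x,x'$ lie in a minimal flow and $\inf_g d(gx,gx')=0$, then $x'=vx$ for some idempotent $v\in\beta G$.

**(F2) Category.** Factor maps of minimal flows are semi-open. Hence images and preimages of residual sets under them are residual. For a continuous open surjection of compact metric spaces, a residual set meets the generic fibre in a relatively residual set (Kuratowski–Ulam).

**(F3) Open lifts.** For every extension $Z'\to B'$ of minimal flows, there are minimal almost one-to-one extensions $Z\to Z'$ and $B\to B'$ and an open extension $Z\to B$ that make the square commute. An extension of minimal flows is almost one-to-one as soon as one fibre is a singleton. It is then proximal.

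**(F4) Group extensions.** In a *group extension*, the fibres are the orbits of a continuous right action of a compact metrizable group commuting with $G$. Every isometric extension $W'\to W$ of minimal flows is a factor, over $W$, of a group extension of $W$.

**(F5) The canonical PI tower** [EGS, V2; dV, Chapter VI]. Let $\pi:X\to Y$ be an extension of minimal flows. There are a countable ordinal $\eta$ and an inverse system of minimal flows $(Y_\alpha)_{\alpha\le\eta}$, with $Y_0=Y$ and with inverse limits at limit ordinals. There are also minimal subflows $X_\alpha\subset X\times_YY_\alpha$, compatible with the projections. They have the following properties.

* Each step $Y_{\alpha+1}\to Y_\alpha$ is either isometric or is the proximal extension in the RIC diagram of $X_\alpha\to Y_\alpha$.
* At a proximal step, $Y_{\alpha+1}$ is by construction a subflow of $2^{X_\alpha}$. Thus the sets
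$$A_w=\{x:(x,w)\in X_{\alpha+1}\},\qquad w\in Y_{\alpha+1},$$
depend continuously on $w$, and distinct points $w$ over the same point of $Y_\alpha$ give distinct sets.
* The map $X_\eta\to Y_\eta$ is RIC and weakly mixing, possibly an isomorphism. Consequently it is open, and all its fibre powers are topologically transitive and have dense minimal points [AMWW, G3].

We need two elementary lemmas.

**Lemma 2.1.** *Let $L\subset X$ be nonempty and closed, and let $\delta>0$. Suppose that proximal tuples are dense in $L^n$ for every $n$, and that $\delta$-separated pairs are dense in $L^2$. Then the generic $K\in2^L$ is a $\delta$-chaotic Cantor set. Moreover:*

1. *If recurrent pairs are dense in $L^2$, the generic $K$ is strongly $\delta$-chaotic.*
2. *Let $x\in X$. Suppose that the points $\delta$-separated from $x$ are dense in $L$, and that for every $n$ the tuples $\bar x$ with $(x,\bar x)$ proximal are dense in $L^n$. Then $K\cup\{x\}$ is $\delta$-chaotic for generic $K$.*

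*Proof.* Since $\delta$-separated pairs are dense, $L$ has no isolated points. Separation and recurrence are $G_\delta$ conditions. By the Kuratowski–Mycielski theorem [K, 19.1], the generic $K$ is a Cantor set satisfying the required conditions on points and pairs.

For each $n$, the condition that $\operatorname{diam}(gK)<1/n$ for some $g\in G_n$ is open in $2^L$. It holds for a dense family of finite sets, so it is generic. The same argument applies to $K\cup\{x\}$ in part 2. ∎

**Lemma 2.2.** *To prove* (II)(b), *it suffices to find for generic $x$ one Cantor set $K\subset\pi^{-1}(\pi x)$ with $K\cup\{x\}$ $\delta$-chaotic.*

*Proof.* For nonempty open $U\subset X$, let $D(U)$ be the set of $x$ that have such a $K$ with $K\cup\{x\}\subset U$. The conditions on $(x,K)$ are Borel. So $D(U)$ is analytic and has the Baire property.

By minimality, every $\delta$-chaotic set has a translate inside $U$, and this translate is again $\delta$-chaotic. Thus the translates of $D(U)$ cover the residual set $D(X)$, and $D(U)$ is nonmeagre.

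The union of the sets $D(U)$ over basic open sets of diameter less than $1/n$ is therefore nonmeagre in every nonempty open set. Hence it is residual. Intersect over $n$. ∎

## 3. The escape lemma

In this section $\theta:Z\to B$ is an open proximal extension of minimal flows, and $Z_b=\theta^{-1}(b)$. Since $\theta$ is open, $b\mapsto Z_b$ is continuous.

The first lemma refines the arguments of Glasner [G2] and van der Woude [W] showing that such extensions are weakly mixing.

**Lemma 3.1.** *There is a residual set $B_0\subset B$ such that the following hold for every $b\in B_0$.*

1. *For every nonempty relatively open $V\subset Z_b$ and every $n$, there is $g\in G_n$ such that $gV$ is $1/n$-dense in $Z_{gb}$.*
2. *For every $z\in Z_b$, the generic $z'\in Z_b$ satisfies $\omega(z,z')=Z\times_BZ$.*

*In particular, recurrent pairs form a dense $G_\delta$ subset of $Z_b^2$.*

*Proof.* (1) Let $V$ belong to a countable base of nonempty open subsets of $Z$. Let $O(V,n)$ be the set of $b$ for which there is $g\in G_n$ such that every point of $Z_{gb}$ is at distance less than $1/n$ from $g(V\cap Z_b)$. This set is open, by compactness and continuity of the fibres.

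We claim that it is dense in $\theta(V)$. Let $U\subset\theta(V)$ be nonempty and open, and let $F$ be a finite $1/n$-dense subset of some fibre $Z_{b'}$. The ultrafilters along which $h^{-1}\to\infty$ form a closed left ideal. By (F1), one of them maps $F$ to a point of $V\cap\theta^{-1}(U)$. Hence there is $h$ with
$$h^{-1}\in G_n,\qquad hF\subset V\cap\theta^{-1}(U).$$
Then $b=hb'$ lies in $U$ and $h^{-1}(V\cap Z_b)\supset F$. This proves the claim. Now put
$$B_0=\bigcap_{V,n}\Bigl(O(V,n)\cup\bigl(B\setminus\overline{\theta(V)}\bigr)\Bigr).$$

(2) Let $V\subset Z_b$ be nonempty and relatively open, and let $U_1\times U_2$ be an open box meeting $Z\times_BZ$. Choose $g_k\to\infty$ with $g_kV$ being $1/k$-dense in $Z_{g_kb}$. Passing to a subsequence, assume $g_kz\to\bar z$.

By minimality, there is $h$ with $h\bar z\in U_1\cap\theta^{-1}\theta(U_2)$. Then $h^{-1}U_2$ meets $Z_{\theta\bar z}$, which is the Hausdorff limit of the sets $\overline{g_kV}$. So for all large $k$,
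$$hg_kz\in U_1\quad\text{and}\quad hg_kV\cap U_2\ne\emptyset.$$
Thus, for each $n$, the open set of $z'\in Z_b$ with $g(z,z')\in U_1\times U_2$ for some $g\in G_n$ is dense. Apply Baire's theorem. ∎

**Lemma 3.2 (escape lemma).** *Let $X$ be a flow and let $z\mapsto A_z$ be a continuous equivariant map $Z\to2^X$. Suppose that*
$$\bigcap_{z\in Z_b}A_z=\emptyset\qquad\text{for every }b\in B. \tag{3.1}$$
*Then there is $\delta>0$ with the following property. For every $b\in B_0$ and every residual subset $R$ of $Z_b$, there is a probability measure $\kappa$ carried by $R$ such that:*

1. *$\kappa\otimes\kappa$-almost every pair is recurrent;*
2. *for every $x\in X$, $\kappa$-almost every $z$ satisfies*
$$\limsup_{g\to\infty}d(gx,gA_z)\ge\delta. \tag{3.2}$$

Condition (3.2) implies that $x$ is $\delta$-separated from every point of $A_z$.

*Proof.* The function $(x,b)\mapsto\max_{z\in Z_b}d(x,A_z)$ is continuous and positive on $X\times B$. Choose $\delta>0$ so that it exceeds $3\delta$ everywhere. Choose $\varepsilon>0$ so that $d(z,z')<2\varepsilon$ implies that $A_z$ and $A_{z'}$ are at Hausdorff distance less than $\delta$. Cover $Z$ by $m\ge2$ sets of diameter less than $\varepsilon$.

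Let $V\subset Z_b$ be nonempty and relatively open, and let $n$ be given. By Lemma 3.1 there is $g\in G_n$ with $gV$ being $\varepsilon$-dense in $Z_{gb}$. Choose a point of $gV$ in each member of the cover that meets $gV$. Allowing repetitions, we obtain $z_1,\dots,z_m\in V$ whose images under $g$ are $2\varepsilon$-dense in $Z_{gb}$. Let $V_j\subset V$ be a relatively open neighbourhood of $z_j$ with $\operatorname{diam}(gV_j)<\varepsilon$. Then
$$\text{for every }x\in X\text{ there is }j\le m\text{ such that }d(gx,gA_z)>\delta\text{ for all }z\in V_j. \tag{3.3}$$
This remains true if the $V_j$ are shrunk. The number $m$ does not depend on $V$ or $n$.

Choose decreasing dense open sets $O_n\subset Z_b^2$ whose intersection consists of recurrent pairs in $R^2$. Starting from $V_\emptyset=Z_b$, construct nonempty relatively open sets $V_s$, for finite words $s$ over $\{1,\dots,m\}$, such that:

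* if $|s|=n$, the children $V_{s1},\dots,V_{sm}$ satisfy (3.3) for some $g_s\in G_{n+1}$;
* $\overline{V_{sj}}\subset V_s$ and $\operatorname{diam}V_{sj}<2^{-|s|}$;
* $V_s\times V_t\subset O_n$ whenever $s\neq t$ both have length $n$.

The last two conditions are achieved by finitely many shrinkings at each level.

The nested sets define a continuous map $\{1,\dots,m\}^{\mathbb N}\to Z_b$. Distinct sequences map to a recurrent pair in $R^2$. Let $\kappa$ be the image of the uniform product measure. It is carried by $R$ and satisfies (1).

Fix $x\in X$. For each word $s$, choose a digit $j(s)$ as in (3.3). For a uniformly random sequence, the events $s_{n+1}=j(s_1\dots s_n)$ are independent and have probability $1/m$. Almost surely infinitely many of them occur, which gives (3.2). ∎

## 4. Li–Yorke chaos

Alternatives (I) and (II)(b) are incompatible by Baire's theorem. To prove that (I) or (II) holds, take the tower (F5). There are three cases.

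### Case 1: $X_\eta\to Y_\eta$ is not an isomorphism

This case is essentially known [AGHSY, SY]. For $b\in Y_\eta$ put $L_b=\{x:(x,b)\in X_\eta\}$, a subset of a fibre of $\pi$. Choose $\delta>0$ so that some $L_b$ has diameter at least $\delta$.

Let $R^n$ be the $n$-th fibre power of $X_\eta\to Y_\eta$. If $U,V\subset R^n$ are nonempty and open, then for some $g$ the set $U\cap g^{-1}V$ is nonempty and so contains a minimal point. That point visits $V$ at times tending to infinity. Hence the generic point of $R^n$ has $\omega$-limit set $R^n$.

Apply (F2) to the open projections $R^{n+1}\to X_\eta$. For generic $(x,b)\in X_\eta$, every $n$ and generic $\bar x\in L_b^n$, the point of $R^{n+1}$ given by $(x,\bar x)$ has full $\omega$-limit set. Such a tuple is proximal, and its pairs are recurrent and $\delta$-separated. Lemmas 2.1 and 2.2, with (F2), give (II).

In the remaining cases $X_\eta$ is the graph of a factor map $\phi:Y_\eta\to X$ over $Y$.

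### Case 2: every proximal step is almost one-to-one

By (F2), the generic $e\in Y_\eta$ projects into a singleton fibre at every proximal step. Fix such an $e$, and let $e'\ne e$ lie over the same point of $Y$. The first level at which $e$ and $e'$ differ is a successor, and the corresponding step must be isometric. So $\inf_gd(ge,ge')>0$.

Suppose that $x'$ lies in the fibre of $\phi(e)$ and $\inf_gd(g\phi(e),gx')=0$. By (F1), $x'=v\phi(e)$ for an idempotent $v$. The points $e$ and $ve$ lie over the same point of $Y$ and have the same image under $v$. Hence $ve=e$ and $x'=\phi(e)$. Thus $\phi(e)$ is $\pi$-distal, and (I) follows from (F2).

### Case 3: some proximal step $Y_{\zeta+1}\to Y_\zeta$ is not almost one-to-one

Put $W=Y_{\zeta+1}$. Let $Z'\to W$ be any minimal proximal extension. For now one can take $Z'=W$; a larger choice is needed in Section 6.

Apply (F3) to $Z'\to Y_\zeta$. We obtain an open proximal extension $\theta:Z\to B$, where $B\to Y_\zeta$ is almost one-to-one. For $z\in Z$ with image $w\in W$, write $A_z=A_w$. For fixed $b$, all the sets $A_z$ with $z\in Z_b$ lie in the fibre of $\pi$ over the image of $b$ in $Y$.

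**Lemma 4.1.** *Condition (3.1) holds.*

*Proof.* The set
$$N=\{(x,b): x\in A_z\text{ for all }z\in Z_b\}$$
is invariant, and it is closed because $\theta$ is open. Suppose it is nonempty. Its image in $X\times Y_\zeta$ is contained in the minimal flow $X_\zeta$, so it equals $X_\zeta$.

Choose $y\in Y_\zeta$ with a single preimage $b\in B$. Then $Z_b$ maps onto the fibre of $W$ over $y$. Every $x$ with $(x,y)\in X_\zeta$ satisfies $(x,b)\in N$. Therefore
$$A_w=\{x:(x,y)\in X_\zeta\}\quad\text{for every }w\in W\text{ over }y.$$
By (F5) there is only one such $w$. So $W\to Y_\zeta$ is almost one-to-one, a contradiction. ∎

**Proof of (II)(b) in Case 3.** Take $B_0$ and $\delta$ from Section 3, and fix a minimal left ideal $I\subset G^*$. The set
$$\mathcal A=\{(x,z):x\in A_z\}$$
is closed and invariant. Apply (F2) to a minimal subset of $\mathcal A$. It shows that the generic $x\in X$ belongs to some $A_{z_0}$ with $b=\theta(z_0)\in B_0$. Fix such $x$, $z_0$ and $b$.

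For each $z\in Z_b$, choose an idempotent $v_z\in I$ with $v_zz=z$, and put $x_z=v_zx$. Since $\theta$ is proximal, $v_zz_0=v_zz=z$. Hence $(x_z,z)=v_z(x,z_0)\in\mathcal A$, that is,
$$x_z\in A_z .$$
For $p\in I$ we have $px_z=pv_zx=px$. So the set $\{x\}\cup\{x_z:z\in Z_b\}$ is proximal. It lies in $\pi^{-1}(\pi x)$.

Let $\kappa$ be given by Lemma 3.2 with $R=Z_b$. Recursively choose points $z(\gamma)\in Z_b$, for $\gamma<\omega_1$, so that (3.2) holds with $z=z(\gamma)$ for the point $x$ and for every point $x_{z(\beta)}$ with $\beta<\gamma$. This is possible because each choice has to avoid only countably many $\kappa$-null sets.

The points $x_{z(\gamma)}$ are then $\delta$-separated from each other and from $x$. After discarding countably many of them, we have a nonempty set without isolated points. Its closure satisfies the hypotheses of Lemma 2.1(2). Lemma 2.2 finishes the proof. ∎

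This solves the Problem. It remains to prove (II)(a) in Case 3.

## 5. Lifting recurrence through a tower

A *tower* over a flow $Z$ is an inverse system of flows $(E_\alpha)_{\alpha\le\tau}$, not necessarily minimal, with the following properties. The ordinal $\tau$ is countable, $E_0=Z$, limit levels are inverse limits, and each step $E_{\alpha+1}\to E_\alpha$ is designated as either a proximal extension or a group extension.

Write $E=E_\tau$. Let $e_\alpha$ be the image of $e\in E$ in $E_\alpha$, and let $\mu^{(\alpha)}$ be the image of $\mu\in M(E)$. Call $\mu$ *balanced* if, at every group step, $\mu^{(\alpha+1)}$ is invariant under the compact group of that step.

A *measured tower* is a tower together with a continuous equivariant map $z\mapsto\lambda_z\in M(E)$ such that each $\lambda_z$ is balanced and carried by the fibre over $z$.

The next lemma is Glasner's construction of relatively invariant measures [G1], applied to balanced measures.

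**Lemma 5.1.** *Given a tower over a minimal flow $W$, there is a minimal proximal extension $Z'\to W$ such that, for every extension $Z\to Z'$, the pulled-back tower $(E_\alpha\times_WZ)$ is a measured tower over $Z$.*

*Proof.* Consider the set of pairs $(w,\mu)$ where $\mu$ is balanced and carried by the fibre over $w$. It is compact and invariant, with convex fibres over $W$. These fibres are nonempty: lift the point mass at $w$ level by level, averaging at group steps and taking inverse limits at limit levels.

By Zorn's lemma, it has a subset $\mathcal C$ that is minimal among compact invariant subsets with nonempty convex fibres.

Let $\mu,\nu\in\mathcal C_w$, and let $D$ be the orbit closure of $(w,(\mu+\nu)/2)$. It projects onto $W$. The fibrewise closed convex hull of $D$ is invariant. It is also compact, being the set of barycentres of the measures on $D$ that project to a point mass in $W$. So it equals $\mathcal C$.

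By Milman's theorem, $D_w$ contains an extreme point of $\mathcal C_w$. This point has the form $(p\mu+p\nu)/2$ with $p\in\beta G$ and $pw=w$. Hence $p\mu=p\nu$, and $\mathcal C\to W$ is proximal.

Let $Z'$ be a minimal subset of $\mathcal C$. If $z\in Z$ lies over $(w,\mu)\in Z'$, let $\lambda_z$ be the product of $\mu$ with the point mass at $z$. ∎

We also need a form of Poincaré recurrence for measures that are recurrent but not invariant.

**Lemma 5.2.** *If $\Omega$ is a flow and $\mu$ is a recurrent point of $M(\Omega)$, then $\mu$-almost every point is recurrent.*

*Proof.* The nonempty closed semigroup $\{p\in G^*:p\mu=\mu\}$ contains an idempotent $p$. It acts on the flow of subprobability measures. If $0\le f\le1$, then $p(f\mu)\le p\mu=\mu$, so $p(f\mu)=(Pf)\mu$ for some function $0\le Pf\le1$.

The map $P$ extends to a positive linear operator that preserves constants and integrals. It is therefore a contraction of $L^2(\mu)$. Since $P^2=P$, it is an orthogonal projection.

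Suppose the conclusion fails. Then there are an open set $U$, an integer $n$ and a Borel set $C\subset U$ of positive measure with $gC\cap U=\emptyset$ for all $g\in G_n$. Thus $p(1_C\mu)(U)=0$, and
$$\|P1_C\|_2^2=\langle P1_C,1_C\rangle=0 .$$
This contradicts $\int P1_C\,d\mu=\mu(C)>0$. ∎

A random sequence is *exchangeable* if its law is invariant under finite permutations of the indices.

**Proposition 5.3.** *For every measured tower over $Z$ there is a residual set $Z^\circ\subset Z$ with the following property. Let $\kappa$ be a probability measure carried by a proximal subset of $Z^\circ$, such that $\kappa\otimes\kappa$-almost every pair is recurrent. Then there is an exchangeable random sequence $(e^i)_{i\ge1}$ in $E$ such that:*

1. *the points $z^i=e^i_0$ are independent with law $\kappa$, and $e^1$ is independent of $z^2$;*
2. *almost surely, the set $\{e^i:i\ge1\}$ is proximal;*
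3. *almost surely, $(e^i,e^j)$ is recurrent for all $i\ne j$.*

*Proof.* **Step 1: conditional measures.** For every $\alpha$, fix a Borel map $\xi\mapsto\lambda_\xi$ from $E_\alpha$ to $M(E)$ that disintegrates every $\lambda_z$ over $E_\alpha$. For $\alpha=0$ use the given map.

To construct such a map, take refining finite Borel partitions $\mathcal Q_n$ of $E_\alpha$ with mesh tending to zero. For $\xi$ over $z$, put
$$\lambda_\xi=\lim_n\lambda_z\bigl(\,\cdot\mid e_\alpha\in\mathcal Q_n(\xi)\bigr)$$
where this is defined, and use a fixed measure elsewhere. The martingale convergence theorem shows that this is a disintegration of each $\lambda_z$.

By uniqueness of disintegration and countability of $G$, for every $z$ and $\lambda_z$-almost every $e$ we have
$$g\lambda_{e_\alpha}=\lambda_{ge_\alpha}\qquad\text{for all }g\in G,\ \alpha\le\tau. \tag{5.1}$$
These choices do not depend on $\kappa$. They also disintegrate $\lambda=\int\lambda_z\,d\kappa(z)$.

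**Step 2: the random sequence.** We construct compatible exchangeable laws $\Theta_\alpha$ on $E_\alpha^{\mathbb N}$, carried by the $G_\delta$ set $\mathcal P_\alpha$ of proximal sequences. Let $\mathcal F_\alpha$ be the $\sigma$-algebra generated by all the coordinates at level $\alpha$. At each level $\beta$ we maintain the following property, for all $i$ and all $\alpha\le\beta$:
$$\text{the conditional law of }e^i_\beta\text{ given }\mathcal F_\alpha\text{ is }\lambda^{(\beta)}_{e^i_\alpha}. \tag{5.2}$$
In particular, $e^i_\beta$ has law $\lambda^{(\beta)}$. Start with $\Theta_0=\kappa^{\mathbb N}$.

*Proximal steps.* Given $\mathcal F_\beta$, choose the points $e^i_{\beta+1}$ independently, with laws $\lambda^{(\beta+1)}_{e^i_\beta}$. By (F1), every lift of a proximal set through a proximal extension is proximal.

*Group steps.* Let $H$ be the compact group of the step. For $\boldsymbol\xi\in\mathcal P_\beta$, let $\mathcal P(\boldsymbol\xi)$ be the set of its proximal lifts.

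This set is nonempty. Indeed, let $p\in G^*$ collapse $\boldsymbol\xi$, and take arbitrary lifts $x^i$. Then $px^i=(px^1)h_i$ for some $h_i\in H$, and $p$ collapses $(x^ih_i^{-1})_i$.

It is also closed. If $h_n\to h$ in $H$, then $d(gxh_n,gxh)\to0$ uniformly in $g$ and $x$. So a limit of proximal lifts of a fixed finite tuple is proximal.

By the theorem on Borel sets with compact sections [K, 28.8], the map $\boldsymbol\xi\mapsto\mathcal P(\boldsymbol\xi)$ is Borel and has a Borel selection. Hence the convex set
$$\mathcal L=\{\Theta\in M(E_{\beta+1}^{\mathbb N}):\Theta\text{ projects to }\Theta_\beta,\ \Theta(\mathcal P_{\beta+1})=1\}$$
is nonempty.

We check that $\mathcal L$ is closed. By Lusin's theorem, $\mathcal P(\cdot)$ is continuous on a compact set of $\Theta_\beta$-measure at least $1-\varepsilon$. The part of $\mathcal P_{\beta+1}$ over this set is compact. It has measure at least $1-\varepsilon$ for every member of $\mathcal L$, and therefore for every weak limit of members of $\mathcal L$.

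The locally finite group of finite permutations acts affinely on the compact convex set $\mathcal L$, so it has a fixed point. Average this fixed point under the diagonal action of $H$, and call the result $\Theta_{\beta+1}$. It belongs to $\mathcal L$, is exchangeable, and is invariant under the diagonal action of $H$.

By this invariance, the conditional law of $e^i_{\beta+1}$ given $\mathcal F_\beta$ is the $H$-invariant probability measure on the fibre over $e^i_\beta$. Since $\lambda$ is balanced, this measure is almost surely $\lambda^{(\beta+1)}_{e^i_\beta}$.

At both kinds of step, (5.2) at level $\beta+1$ now follows from the tower property of conditional expectations.

*Limit levels.* Take the inverse limit of the laws. Proximality passes to inverse limits by compactness of $G^*$. Property (5.2) passes to the limit because continuous functions from lower levels are uniformly dense.

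This constructs the sequence and proves (2). Property (5.2) with $\alpha=0$ gives (1).

**Step 3: recurrence.** Let $f$ be a Borel map from $E_\alpha$ to a separable metric space. Call a pair $(\xi^1,\xi^2)$ *$f$-recurrent* if there are $g_n\to\infty$ with $f(g_n\xi^i)\to f(\xi^i)$ for $i=1,2$. This is a Borel condition. We prove the following by induction on $\alpha$.

> For every such $f$ there is a residual set $Z(f)\subset Z$, independent of $\kappa$, such that $(e^1_\alpha,e^2_\alpha)$ is almost surely $f$-recurrent whenever $\kappa$ is carried by $Z(f)$.

Here $\kappa$ is any measure carried by a proximal set for which almost every pair is recurrent, and the sequence is constructed as in Step 2. Taking $Z^\circ=Z(\mathrm{id}_E)$ and using exchangeability then proves (3).

By embedding the target, we may assume that $f$ takes values in the Hilbert cube $Q$, viewed as a compact convex subset of $\ell^2$.

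*Level zero.* Let $Z(f)$ be an invariant residual set on which the restriction of $f$ is continuous. Every recurrent pair in $Z(f)^2$ is $f$-recurrent.

For a successor level, let $f:E_{\alpha+1}\to Q$, and put $F(x)=(f(gx))_{g\in G}$. This is a Borel equivariant map into the shift $Q^G$. If $(F(x),F(x'))$ is recurrent, then $(x,x')$ is $f$-recurrent.

*Proximal steps.* Define the Borel map
$$\bar f:E_\alpha\to M(Q^G),\qquad \bar f(\xi)=F_*\lambda_\xi^{(\alpha+1)},$$
and put $Z(f)=Z(\bar f)$. Let $\mu_i=\bar f(e^i_\alpha)$. By induction and (5.1), the pair $(\mu_1,\mu_2)$ is almost surely recurrent. Hence so is the measure $\mu_1\otimes\mu_2$.

By construction, this product is the conditional law of $(F(e^1_{\alpha+1}),F(e^2_{\alpha+1}))$ given $\mathcal F_\alpha$. Lemma 5.2 gives the claim.

*Group steps.* Let $\mathcal H$ be the space of measurable maps $H\to Q^G$, modulo Haar-null sets, with the metric $\int d(\psi(h),\psi'(h))\,dh$. It is separable. The group $G$ acts on it by homeomorphisms. The group $H$ acts continuously by isometries, through $(\psi h)(h')=\psi(hh')$. The two actions commute.

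The Borel map $\Phi:E_{\alpha+1}\to\mathcal H$ given by $\Phi(x)(h)=F(xh)$ is equivariant for both actions. It descends to a Borel map $\bar f:E_\alpha\to\mathcal H/H$. Put $Z(f)=Z(\bar f)$.

Let $\psi=(\Phi(e^1_{\alpha+1}),\Phi(e^2_{\alpha+1}))$. By induction and compactness of $H$, the closed set
$$S=\{k\in H^2:\psi k\in\omega(\psi)\}$$
is almost surely nonempty. We now use Furstenberg's argument for group extensions [F, Chapter 1]. If $k,k'\in S$, then
$$\psi k'k\in\omega(\psi)k=\omega(\psi k)\subset\omega(\psi).$$
So $S$ is a closed subsemigroup of a compact group, and it contains the identity. Thus $g_n\psi\to\psi$ for some $g_n\to\infty$.

Along a subsequence, this convergence holds Haar-almost everywhere. Hence, almost surely, $(e^1_{\alpha+1}h,e^2_{\alpha+1}h)$ is $f$-recurrent for almost every $h\in H$. The law $\Theta_{\alpha+1}$ is invariant under the diagonal action of $H$, so Fubini's theorem gives the claim.

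*Limit levels.* Let $\beta_n\uparrow\alpha$. For $\xi\in E_{\beta_n}$ put
$$m_n(\xi)=\int f(e_\alpha)\,d\lambda_\xi(e),\qquad v_n(\xi)=\int\|f(e_\alpha)-m_n(\xi)\|^2\,d\lambda_\xi(e).$$
Let $f_n=(m_n,v_n)$ and $Z(f)=\bigcap_nZ(f_n)$. By martingale convergence, for $i=1,2$,
$$\varepsilon_n:=\mathbb E\,v_n(e^i_{\beta_n})=\mathbb E\,\|f(e^i_\alpha)-m_n(e^i_{\beta_n})\|^2\longrightarrow0 .$$

By induction, there is almost surely $g_n\in G_n$ such that, for both values of $i$,
$$\|m_n(g_ne^i_{\beta_n})-m_n(e^i_{\beta_n})\|<\tfrac1n,\qquad |v_n(g_ne^i_{\beta_n})-v_n(e^i_{\beta_n})|<\tfrac1n .$$
Take the first such element in a fixed enumeration of $G$. Then $g_n$ is $\mathcal F_{\beta_n}$-measurable. By (5.1) and (5.2), the conditional law of $g_ne^i$ given $\mathcal F_{\beta_n}$ is $\lambda_{g_ne^i_{\beta_n}}$. Therefore
$$\mathbb E\,\|f(g_ne^i_\alpha)-m_n(g_ne^i_{\beta_n})\|^2=\mathbb E\,v_n(g_ne^i_{\beta_n})\le\varepsilon_n+\tfrac1n .$$
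By the triangle inequality, $f(g_ne^i_\alpha)\to f(e^i_\alpha)$ in $L^2$ for $i=1,2$. A subsequence converges almost surely. This completes the induction. ∎

## 6. Proofs of Theorem A and Corollary B

**Proof of (II)(a) in Case 3.** Recall that $W=Y_{\zeta+1}$. We first build a tower over $W$, in the sense of Section 5, whose levels map to the flows $Y_\alpha$ for $\zeta+1\le\alpha\le\eta$. At a proximal step, pull back that step. At an isometric step, pull back a group extension covering it, as provided by (F4). Take inverse limits at limit levels. The top of this tower maps to $Y_\eta$ over $W$.

Let $Z'\to W$ be given by Lemma 5.1, and use this $Z'$ in Case 3 of Section 4. We obtain:

* an open proximal extension $\theta:Z\to B$ satisfying (3.1);
* a measured tower over $Z$, with top $E$;
* a continuous equivariant map $\Psi:E\to Y_\eta\to X$.

The graph of $\phi:Y_\eta\to X$ projects to $X_{\zeta+1}$. So $\Psi$ maps the fibre of $E$ over $z$ into $A_z$.

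Let $Z^\circ$ be given by Proposition 5.3. For generic $b\in B$, we have $b\in B_0$, and $R=Z^\circ\cap Z_b$ is residual in $Z_b$. Fix such a $b$ and take $\kappa$ from Lemma 3.2. The set $Z_b$ is proximal, so Proposition 5.3 applies. Put $x^i=\Psi(e^i)\in A_{z^i}$.

Almost surely the set $\{x^i\}$ is proximal and its pairs are recurrent. Since $x^1$ is independent of $z^2$, (3.2) and Fubini's theorem give
$$\limsup_{g\to\infty}d(gx^1,gx^2)\ge\limsup_{g\to\infty}d(gx^1,gA_{z^2})\ge\delta$$
almost surely. By exchangeability, all pairs $(x^i,x^j)$ with $i\ne j$ are almost surely $\delta$-separated. In particular the points are distinct.

An exchangeable sequence is stationary. By the ordinary Poincaré recurrence theorem, each $x^i$ is almost surely a limit of later terms. So the closure of $\{x^i\}$ satisfies the hypotheses of Lemma 2.1(1). It contains a strongly $\delta$-chaotic Cantor set, which lies in the fibre of $\pi$ over the image of $b$.

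By (F2), these images form a residual subset of $Y$. This proves (II)(a) and completes the proof of Theorem A. ∎

**Proof of Corollary B.** Let $T:X\to X$ be minimal with no distal point. Its natural extension $\hat X$, the space of backward orbits $(x_0,x_{-1},\dots)$, is a minimal $\mathbb Z$-flow. Give it the metric $\sum_{j\ge0}2^{-j-1}d(x_{-j},x'_{-j})$.

Any lifts of a forward proximal pair are forward proximal, so $\hat X$ has no distal point. By Theorem A it contains a strongly $\delta$-chaotic Cantor set $K$.

The upper limit of the distance between two forward orbits in $\hat X$ is at most the corresponding upper limit for their projections. So the projection is injective on $K$, and its image is strongly $\delta$-chaotic.

A Li–Yorke sensitive system has no distal point, which gives statement 1. Statements 2 and 3 follow by contraposition. ∎

## 7. Proof of Theorem C

We construct a minimal proximal skew product with Cantor fibre, and then collapse a null family of sets over one orbit.

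### The fibre maps

Let $C$ be a Cantor set. Choose a finite symmetric set $\Sigma$ of homeomorphisms of $C$ that contains:

* the identity;
* generators of a minimal proximal action, such as that of $F_2$ on its boundary;
* a map $a$ conjugate to the shift on $(\{0,1\}^{\mathbb N})^{\mathbb Z}$;
* the map $b(j,c)=(j+1,c)$, where $C$ is identified with the one-point compactification of $\mathbb Z\times C'$ for a Cantor set $C'$.

Put $D_k=\{-k,\dots,k\}\times C'$. Then $\operatorname{diam}(b^nD_k)\to0$ as $|n|\to\infty$.

The *value* of a word $w=s_1\dots s_n$ over $\Sigma$ is $[w]=s_n\circ\dots\circ s_1$. Let $\Sigma_k$ be the set of values of words of length $k$.

### Blocks

We define *level-$k$ blocks* $w_k(s)$ (for $s\in\Sigma$), $u_k$ and $r_k$. They have a common length $\ell_k$ and satisfy $[w_k(s)]=s$. Start with $w_0(s)=s$, $u_0=b$ and $r_0=a$.

Given the level-$k$ blocks, choose a concatenation $t_k$ of them with $[t_k]=\mathrm{id}$ and the following property.

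> **(T)** For all level-$k$ blocks $v,v'$, every prefix $q$ of $vv'$ and every $\gamma\in\Sigma_k$, the word $t_k$ has a prefix $pvv'$, where $p$ is a concatenation of level-$k$ blocks and $[pq]=\gamma$.

The finitely many requirements can be met one after another, because every element of the group generated by $\Sigma$ is the value of a concatenation of blocks $w_k(s)$.

For an integer $m=m_k\ge1$, put
$$\begin{aligned}
w_{k+1}(s)&=t_k\;w_k(\mathrm{id})^m\,w_k(s)\,w_k(\mathrm{id})^m\;t_k,\\
u_{k+1}&=t_k\;w_k(b)^m\,u_k\,w_k(b)^m\;t_k,\\
r_{k+1}&=t_k\;r_k^{\,2m+1}\;t_k.
\end{aligned}$$

The finite set $\Gamma_k$ of values of prefixes of $w_{k+1}(b)$ does not depend on $m_k$. We can therefore choose $m_k$ so large that
$$\operatorname{diam}(\gamma b^nD_k)<\frac1{k+1}\qquad(\gamma\in\Gamma_k,\ |n|\ge m_k) \tag{7.1}$$
and
$$(2m_k+1)\ell_k\ge(1-2^{-k-2})\ell_{k+1}. \tag{7.2}$$

### The skew product

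Let $Y$ consist of the pairs $(y,o)\in\Sigma^{\mathbb Z}\times\varprojlim\mathbb Z/\ell_k\mathbb Z$ such that $y_{[n,n+\ell_k)}$ is a level-$k$ block whenever $n+o_k\equiv0\pmod{\ell_k}$. Let $\sigma$ be the shift, and let $\mathbb Z$ act on $Y$ by $(y,o)\mapsto(\sigma y,o+1)$.

Any fixed window lies in two consecutive level-$k$ blocks when $k$ is large. So each fibre of $Y$ over the odometer has at most $(|\Sigma|+2)^2$ points. In particular $h_{\rm top}(Y)=0$.

Define
$$T:Y\times C\to Y\times C,\qquad T(y,o,c)=(\sigma y,o+1,y_0(c)).$$

*Minimality.* A nonempty basic open set prescribes a finite window of $y$, a residue $o_j$, and a nonempty open set $U\subset C$. For large $k$, the first two prescriptions are realized at some position inside a pair $vv'$ of level-$k$ blocks. Let $q$ be the prefix of $vv'$ before that position. By compactness, for large $k$ every point of $C$ is moved into $U$ by an element of $\Sigma_k$.

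Every forward orbit reaches the beginning of a level-$(k+1)$ block, and that block starts with $t_k$. Let $c'$ be the fibre coordinate at that moment. Apply (T) with an element $\gamma$ satisfying $\gamma c'\in U$. After $|pq|$ further steps, the orbit is in the given open set.

*Proximality over $Y$.* Given $\varepsilon>0$, compactness provides $k$ such that every pair in $C$ is brought within $\varepsilon$ by some element of $\Sigma_k$. By (T), every pair in a fibre comes within $\varepsilon$ while the base point passes through $t_k$.

*Entropy.* Put $N_k=\prod_{j<k}(2m_j+1)$. By (7.2), $N_k\ge\ell_k/2$. By induction, $[r_k]=a^{N_k}$, and every $a^j$ with $0\le j<N_k$ is the value of a proper prefix of $r_k$.

For each integer $M$ there is $\varepsilon>0$ such that $a$ has $(N,\varepsilon)$-separated sets, in Bowen's sense, of size $M^N$ for all $N$. Place such a set with $N=N_k$ over a point of $Y$ that reads $r_k$ from coordinate zero. It is then $(\ell_k,\varepsilon)$-separated for $T$. Thus $h_{\rm top}(T)\ge\frac12\log M$ for every $M$.

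### Collapsing pieces over one orbit

Nest the words $u_k$ about their centres, with $u_0$ at coordinate zero. Together with their positions, they define a point $y^*\in Y$. Its sequence is
$$\cdots w_1(b)^{m_1}\,t_0\,w_0(b)^{m_0}\;b\;w_0(b)^{m_0}\,t_0\,w_1(b)^{m_1}\,t_1\,w_2(b)^{m_2}\cdots.$$

Let $\gamma_n:C\to C$ be the fibre map of $T^n$ over $y^*$. Suppose that $n$ lies in one of the displayed copies of $t_k$ or $w_{k+1}(b)$, on either side of the origin. At the left end of that copy, the fibre map is $b^j$ for some $|j|\ge m_k$. Since $t_k$ is a prefix of $w_{k+1}(b)$, it follows that $\gamma_n=\gamma b^j$ with $\gamma\in\Gamma_k$. By (7.1),
$$\operatorname{diam}(\gamma_nD_i)\to0\quad\text{as }|n|\to\infty,\qquad\text{for every }i. \tag{7.3}$$

In particular, the family $\{\gamma_n\}$ is equicontinuous on each set $\{j\}\times C'$. Partition this set into finitely many nonempty clopen pieces $P$ with
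$$\sup_n\operatorname{diam}(\gamma_nP)<\frac1{|j|+1}.$$
Consider the compact sets $T^n(\{y^*\}\times P)$, for all $n\in\mathbb Z$ and all the pieces $P$. They are pairwise disjoint, because $y^*$ is not periodic. By (7.3) and the choice of pieces, only finitely many have diameter above any given positive number.

Collapsing each of these sets to a point therefore defines a closed invariant equivalence relation. Let $X$ be the quotient. It is a minimal compact metric system and a proximal extension $\pi:X\to Y$. The map $\pi$ is open, because the projection $Y\times C\to Y$ is open and factors through the quotient map.

Over the orbit of $y^*$, each fibre is the one-point compactification of a countably infinite discrete set. All other fibres are copies of $C$. The orbit of $y^*$ is null for every invariant measure on $Y$. So the quotient map is an isomorphism for every invariant measure, and $h_{\rm top}(X)=\infty$ by the variational principle.

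All fibres are infinite and proximal, so $X$ has no distal point. Let $x$ be an isolated point of $\pi^{-1}(y^*)$. Every point proximal to $x$ lies over the same point of the odometer, hence in one of finitely many fibres of $\pi$. So $x$ is isolated among the points proximal to it, and $X$ is not Li–Yorke sensitive. ∎

### The questions of Cao and Shao

* **Question 1** asks whether, in a nontrivial open proximal extension, every $x$ forms a transitive point of $X\times_YX$ with the generic point of its fibre. This fails at an isolated point of a fibre in Theorem C. By Lemma 3.1(2), it does hold for every point of a generic fibre.
* **Question 2** is the Problem of Section 1. Theorem A answers it positively.
* **Question 3** asks whether all fibres of an open extension of minimal flows that is not finite-to-one are perfect. Theorem C answers it negatively.
* **Question 4** asks whether open proximal extensions of minimal homeomorphisms preserve topological entropy. Theorem C answers it negatively.
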